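\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\perfd}{\mathrm{perfd}}

\begin{document}

\title{Serre's dimension inequality for Hilbert functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Serre's dimension inequality is the leading term of an inequality between Hilbert functions that holds over every regular local ring, including the ramified ones. The same argument answers Lech's 1964 question on Hilbert functions for every residually rational local algebra that maps to a finite flat complete intersection. We combine Ma's reduction to the diagonal through $A_{\inf}$ with a real-valued filtration on the Witt vectors of a tilt.
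\end{abstract}

\maketitle

\section{Introduction}

For a finitely generated module $N$ over a Noetherian local ring $(R,\m)$, write
$$H_N(z)=\sum_{i\geq 0}\ell(\m^iN/\m^{i+1}N)\,z^i,\qquad \frac{H_N(z)}{(1-z)^j}=\sum_{i\geq 0}H^{(j)}_N(i)\,z^i .$$
Thus $H_N^{(j)}$ is the $j$-fold sum of the Hilbert function. Our main result says that, whatever the singularities of $S/P$, intersecting with a prime $P$ of height $h$ costs at most $h$ summations.

\begin{theorem}\label{thm:main}
Let $S$ be a regular local ring, let $P$ be a prime ideal of height $h$, and let $N$ be a finitely generated $S$-module. There is an integer $j$, depending only on $\dim(S/P)$, such that
$$H^{(h+j)}_{N/PN}(i)\geq H^{(j)}_N(i)\quad\text{for all } i\geq 0.$$
In particular $H_{N/PN}(z)\geq (1-z)^hH_N(z)$ for all real $0<z<1$.
\end{theorem}

Equality holds when $P$ is generated by part of a regular system of parameters whose initial forms are a regular sequence on $\operatorname{gr}_\m N$. Comparing poles at $z=1$ gives:
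\begin{enumerate}
\item[(a)] $\dim(N/PN)\geq\dim(N)-h$, which is Serre's dimension inequality;
\item[(b)] $e(N/PN)\geq e(N)$ whenever equality holds in (a).
\end{enumerate}
For example, if two primes $P,Q$ have complementary dimensions and meet only at the closed point, then $\ell(S/(P+Q))\geq\max\{e(S/P),e(S/Q)\}$.

Let us place this in context. Serre \cite{Ser65} proved (a) for all regular local rings. When $S$ contains a field, his reduction to the diagonal also yields Theorem \ref{thm:main}. Positivity of the intersection multiplicity $\chi$ was recently proved in the ramified case by OpenAI \cite{OAa}, with further proofs by Ma \cite{Ma26} and Lau \cite{Lau26}. In the unramified case, Skalit \cite{Ska} proved $\chi(M,N)\geq e(M)e(N)$. These are statements about an Euler characteristic. In the ramified case they do not give (b), since the classical inequality $\chi(M,N)\leq\ell(M\otimes N)$ itself comes from the diagonal. Theorem \ref{thm:main} concerns actual lengths, and it allows intersections of any dimension.

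Our second result concerns a question of Lech \cite{Lec64}: if $R\to E$ is a flat local map of rings of the same dimension, is $H^{(j)}_E\geq H^{(j)}_R$ for some $j$? Hironaka \cite{Hir70} asked for this with $j=1$. The consequence $e(E)\geq e(R)$ is Lech's multiplicity conjecture, proved in \cite{OAb}. For Hilbert functions, Lech treated complete intersection fibers. Other classes of fibers were treated by Herzog \cite{Her90,Her91} and Richter \cite{Ric02}. We show that it is enough for $E$ to \emph{map} to a flat complete intersection.

\begin{theorem}\label{thm:lech}
Let $R\to E\to R'$ be local maps of Noetherian local rings, where $R$ and $E$ have the same residue field. Suppose that $R\to R'$ is finite and flat, and that its closed fiber is a complete intersection. There is an integer $j$, depending only on the embedding dimension of $R$, such that
$$H^{(j)}_E(i)\geq H^{(j)}_R(i)\quad\text{for all } i\geq 0.$$
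\end{theorem}

Nothing is assumed about the fiber of $R\to E$, and $E$ need not be flat. For instance, the theorem applies to every $R$-subalgebra of $R[x_1,\dots,x_c]/(x_1^{a_1}-f_1,\dots,x_c^{a_c}-f_c)$ with $f_i\in\m$ and $a_i\geq1$.

These results fall short of a full answer in three ways. We do not settle Lech's question for arbitrary flat maps. We do not obtain $j=1$. Finally, over a field the diagonal gives the sharper bound $H_{M\otimes N}(z)\geq(1-z)^{\dim S}H_M(z)H_N(z)$, which we do not prove in the ramified case.

\subsection*{Outline of the proof}
Both theorems follow from Theorem \ref{thm:key}, which concerns a $d$-dimensional domain $D$ that is finite over $S$. For Theorem \ref{thm:main} one takes $D=S/P$. We replace $D$ by a perfectoid algebra $B$ with tilt $C$.

The first step, in Section \ref{sec:first}, finds $d$ elements $y_1,\dots,y_d$ of $C$ that behave like coordinates. Generators of the relevant ideal of $D$ have lifts to $W(C)$ whose reductions have $y$-order at least $w$, for every $w<1$. By Frobenius, the normalized colength of a monomial ideal in the $y_i^{1/p^\infty}$ is a constant times a Euclidean volume.

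The second step, in Section \ref{sec:second}, filters $N\otimes_{W(k)}W(C)$. Its Hilbert function is exactly the convolution of those of $N$ and $C$. Cutting by $\dim S$ diagonal equations gives $N\otimes_SB$, and so bounds the Hilbert function of that module from below. Counting generators bounds it from above in terms of $N/PN$. The unknown constant occurs in both bounds and cancels.

\subsection*{Attribution}
The idea of lifting to $W(C)=A_{\inf}(B)$ and then cutting by the diagonal is Ma's \cite{Ma26}. Our use of valuations in Proposition \ref{prop:param} is modeled on his bound for an analytic spread. The filtration in Lemma \ref{lem:witt} is a form of the Gauss norm on Witt vectors (see \cite{Ked13}). The estimate for cutting by one equation is the elementary one used in \cite{Sin74}. The deep inputs are perfectoidization \cite{BS22} and the finiteness and positivity of perfectoid Hilbert--Kunz multiplicity \cite{CLMST}.

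\section{The Hilbert function inequality: the first step}\label{sec:first}

This section constructs the filtered ring in which we will compute.

\begin{setting}\label{set:data}
Let $(S,\m,k)$ be a complete regular local ring of dimension $n$, with $k$ algebraically closed of characteristic $p>0$. Fix a regular system of parameters $u_1,\dots,u_n$. Let $S\to D$ be a module-finite local map to a local domain of dimension $d\geq1$. Let $K$ be an $\m$-primary ideal and put $R=S/K$. Let $(E,\n)$ be an Artinian local $R$-algebra with a map of $R$-algebras $E\to D/KD$.

Let $b_1,\dots,b_n\in D$ be the images of $u_1,\dots,u_n$. Let $b_{n+1},\dots,b_r\in\m_D$ lift the images of a set of generators of $\n$. The ideal $\fa=(b_1,\dots,b_r)$ is $\m_D$-primary.
\end{setting}

We attach to $D$ a perfectoid algebra $B$, its tilt $C$, and an element $\varpi\in C$ with $\varpi^\sharp=p$.
\begin{itemize}
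\item If $pD=0$, choose a Noether normalization $k[[x_1,\dots,x_d]]\subseteq D$. Put $B=C=D_{\mathrm{perf}}$ and $\varpi=0$.
\item Otherwise put $x_1=p$ and choose a finite extension $A=W(k)[[x_2,\dots,x_d]]\subseteq D$. Let $A_\infty$ be the $p$-completion of $A[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$. Put $B=(D\otimes_AA_\infty)_{\perfd}$, a perfectoid ring by \cite[Theorem 10.11]{BS22}. Put $C=B^\flat$ and $\varpi=x_1^\flat$.
\end{itemize}
In both cases $\theta\colon W(C)\to B$ is surjective with kernel $(p-[\varpi])$, and $B/pB=C/\varpi C$.

The ring $C$ is local with residue field $k$. This is clear in the first case. In the second, the universal property of $B$ shows that $B/pB$ and $(D\otimes_AA_\infty)/p$ have the same perfection. The latter ring is local with residue field $k$, and $C$ is $\varpi$-complete.

View $C$ as an algebra over $k[X_1^{1/p^\infty},\dots,X_d^{1/p^\infty}]$ through $X_i\mapsto x_i^\flat$. Let $\lambda$ be Faltings' normalized length on modules killed by a power of $(X_1,\dots,X_d)$; see \cite[Section 2.2]{CLMST}. We use three facts.
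\begin{enumerate}
\item[(L1)] $\lambda$ is additive on short exact sequences.
\item[(L2)] $\lambda(C/J^{[p]})=p^d\lambda(C/J)$ for every ideal $J$ containing a power of $(X_1,\dots,X_d)$.
\item[(L3)] $0<\lambda(B/\fa B)<\infty$.
\end{enumerate}
Fact (L2) follows from the definition, because Frobenius is a semilinear bijection $C/J\to C/J^{[p]}$. In (L3), note that $p\in\fa$. If $pD=0$, the number in question is $e_{\mathrm{HK}}(\fa)$. Otherwise it is the perfectoid Hilbert--Kunz multiplicity of $\fa$, since the normalized lengths over $A_\infty$ and over its tilt agree on modules killed by $p$. That multiplicity lies between $1$ and $e(\fa)$; see \cite[Theorem E and Section 4]{CLMST}.

Suppose a $W(C)$-module has a finite filtration whose factors are $C$-modules killed by a power of $(X_1,\dots,X_d)$. We define its length $\lambda$ by summing over the factors. By Schreier refinement, this is well defined and additive.

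We begin by lifting the $b_i$ to $W(C)$. The lifts are chosen with some care, so that the ramified and unramified cases can be treated together. Since $\sharp\colon C\to B/pB$ is onto, we can write
$$b_i=\alpha_i^\sharp+p\beta_i^\sharp+p^2\theta(\epsilon_i),\qquad \alpha_i\in\m_C,\quad \beta_i\in C,\quad \epsilon_i\in W(C).$$
Put
$$\widetilde b_i=[\alpha_i]+[\varpi\beta_i]+p^2\epsilon_i,\qquad \overline b_i=\alpha_i+\varpi\beta_i,\qquad \fb=(\overline b_1,\dots,\overline b_r)\subseteq C.$$
Then $\theta(\widetilde b_i)=b_i$, and $\overline b_i$ is the reduction of $\widetilde b_i$ modulo $p$.

\begin{lemma}\label{lem:diagonal}
In Setting \ref{set:data}, we have $\varpi\in\fb$ and $B/\fa B=C/\fb$. Moreover $\theta$ induces an isomorphism of $R$-algebras
$$\big(R\otimes_{W(k)}W(C)\big)\big/\big(u_i\otimes1-1\otimes\widetilde b_i: 1\leq i\leq n\big)\;\cong\; B/KB .$$
\end{lemma}

\begin{proof}
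Let $\widetilde K$ be the kernel of the surjection $W(k)[U_1,\dots,U_n]\to R$ given by $U_i\mapsto u_i$. Map this polynomial ring to $W(C)$ by $U_i\mapsto\widetilde b_i$. The left side of the asserted isomorphism is $W(C)/\widetilde KW(C)$, and $\theta$ maps $\widetilde KW(C)$ onto $KB$. So we must show that $\ker\theta\subseteq\widetilde KW(C)$.

Choose $M$ with $\m^M\subseteq K$. Write $p=\sum_{i\leq n}(g_i(u)+s_i)u_i$ in $S$, with $g_i\in W(k)[U]$ and $s_i\in\m^M$. Lift the image of $s_i$ in $B$ to an element $\widetilde s_i\in(\widetilde b_1,\dots,\widetilde b_n)^MW(C)$, and set
$$\eta=p-\sum_{i\leq n}\big(g_i(\widetilde b)+\widetilde s_i\big)\widetilde b_i .$$
Then $\eta\in\ker\theta$. Also $\eta\in\widetilde KW(C)$, because $\widetilde K$ contains $p-\sum g_iU_i$ and $(U)^M$.

Under $W(C)\to W(k)$, each $\widetilde b_i$ maps into $p^2W(k)$. Hence both $\eta$ and $p-[\varpi]$ map to unit multiples of $p$. As $W(C)$ is local, $\eta$ is a unit multiple of $p-[\varpi]$, and so it generates $\ker\theta$. This proves the isomorphism.

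Reducing $\eta$ modulo $p$ gives $\varpi\in\fb$. Finally,
\[
B/\fa B=W(C)/(\eta,\widetilde b_1,\dots,\widetilde b_r)=W(C)/(p,\widetilde b_1,\dots,\widetilde b_r)=C/\fb.\qedhere
\]
\end{proof}

Given $y_1,\dots,y_d\in C$ and a real number $t$, let $I_t$ be the ideal generated by the monomials $y^\nu$ with $\nu\in\mathbb Z[1/p]_{\geq0}^d$ and $\sum\nu_i\geq t$. Thus $I_t=C$ for $t\leq0$, we have $I_sI_t\subseteq I_{s+t}$, and Frobenius maps $I_t$ bijectively onto $I_{pt}$. The next result supplies the coordinates promised in the outline.

\begin{proposition}\label{prop:param}
In Setting \ref{set:data}, there are $y_1,\dots,y_d\in\fb$ such that $\fb\subseteq I_w$ for every $w<1$.
\end{proposition}

\begin{proof}
Since $k$ is infinite, $\fa$ has a reduction generated by $d$ elements $y_j'=\sum_i[\gamma_{ji}]b_i$ with $\gamma_{ji}\in k$. Put $y_j=\sum_i\gamma_{ji}\overline b_i$.

\medskip
\noindent\textbf{Claim.} \emph{Let $L$ be a perfect field, complete for a rank one absolute value. Let $C\to\cO_L$ be a ring map for which $\rho:=\max_i|\overline b_i|$ satisfies $0<\rho<1$. Then $\max_j|y_j|=\rho$.}

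\medskip
By Lemma \ref{lem:diagonal} we have $|\varpi|\leq\rho$, and hence $|\alpha_i|\leq\rho$. The untilt $\cO^\sharp=W(\cO_L)/(p-[\varpi])$ is a rank one valuation ring, with an absolute value satisfying $|x^\sharp|=|x|$; see \cite[Section 3.5]{KL15}. (It equals $\cO_L$ if $\varpi$ maps to zero.) It is a $B$-algebra, and $|p|=|\varpi|\leq\rho$ in it.

Fix $\gamma\in k^r$ and consider
$$\delta=\sum_i[\gamma_i]\big([\alpha_i]+[\varpi\beta_i]\big)-\Big[\sum_i\gamma_i\overline b_i\Big]\in W(\cO_L).$$
Choose $\pi\in\cO_L$ with $|\pi|=\rho$. Every term of $\delta$ is divisible by $[\pi]$, and $\delta$ vanishes modulo $p$. So $\delta\in p[\pi]W(\cO_L)$. Passing to $\cO^\sharp$, we find
\begin{equation}\label{eq:close}
\Big|\sum_i[\gamma_i]b_i-\Big(\sum_i\gamma_i\overline b_i\Big)^\sharp\Big|\leq\max\{\rho|p|,|p|^2\}<\rho .
\end{equation}
Taking $\gamma$ to be the standard basis vectors gives $\max_i|b_i|=\rho$. Since the $y_j'$ generate a reduction of $\fa$, we get $\max_j|y_j'|=\rho$. A second use of \eqref{eq:close} proves the Claim.

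Now let $b\in\fb$ and $m\geq1$. We show that $b^{m+1}$ is integral over $(y)^m$, where $(y)=(y_1,\dots,y_d)$. By the valuative criterion \cite[Sections 1.1 and 6.8]{HS06}, it suffices to prove $b^{m+1}\in(y)^mV$ for each map $C\to V$ to a valuation ring. Since $C$ is local, we may shrink $V$ and assume the map is local.

Write $\fb V=\pi V$, where $\pi$ is a nonunit. We may assume $\pi\neq0$. The localization of $V/\bigcap_l\pi^lV$ at $\sqrt{\pi V}$ is a rank one valuation ring. Apply the Claim to its completed perfection. It gives an index $j$ with $|y_j|=|\pi|\in(0,1)$. Then $y_j^m\notin\pi^{m+1}V$, so $b^{m+1}\in\pi^{m+1}V\subseteq y_j^mV$, as required.

An equation of integral dependence of degree $c$ now gives $b^{(m+1)l}\in(y)^{m(l-c)}$ for all $l\geq c$. Let $q$ be a large power of $p$ and take $l=\lfloor q/(m+1)\rfloor$. Then $b^q\in I_{m(l-c)}$, so $b\in I_{m(l-c)/q}$. Letting $q\to\infty$ and then $m\to\infty$ finishes the proof.
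\end{proof}

Fix such $y_1,\dots,y_d$. Then $(y)\subseteq\fb$. Also $(y)$ contains a power of $\fb$, because $I_d\subseteq(y)$. Since $\fb$ is finitely generated, (L3) and Lemma \ref{lem:diagonal} give
$$0<\lambda_0:=\lambda(C/(y))<\infty .$$
Write $t_+=\max\{t,0\}$ and $(\Delta f)(t)=f(t)-f(t-1)$.

\begin{lemma}\label{lem:volume}
For every real $t$,
$$\lambda(C/I_t)=\lambda_0\frac{t_+^d}{d!},\qquad \lambda\big(C/(I_t+(y))\big)=\lambda_0\,\Delta^d\Big(\frac{t_+^d}{d!}\Big).$$
\end{lemma}

\begin{proof}
Let $q$ and $Q$ be powers of $p$. Let $J$ be an ideal generated by monomials in the $y_i^{1/q}$, including all the $y_i^Q$. Adding one monomial at a time, we can filter $C/(y_1^Q,\dots,y_d^Q)$ by a chain of $(qQ)^d$ steps that passes through $J$. Each factor is a quotient of $C/(y_1^{1/q},\dots,y_d^{1/q})$.

By (L2), each factor has length at most $\lambda_0q^{-d}$, while the total length is $\lambda_0Q^d$. So every factor has length exactly $\lambda_0q^{-d}$. Therefore $\lambda(C/J)$ is $\lambda_0$ times the volume of the region under the staircase defining $J$.

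The ideal $I_t$ lies between the two ideals generated by the monomials in the $y_i^{1/q}$ of degree at least $t$ and at least $t-d/q$. Let $q\to\infty$. The two lengths in the statement are then $\lambda_0$ times the volume of $\{\sum\nu_i\leq t\}$ in $[0,\infty)^d$ and in $[0,1]^d$ respectively. The second volume is computed by inclusion--exclusion.
\end{proof}

It remains to lift the filtration to $W(C)$. In Witt coordinates, put
$$\cI_t=\{(c_0,c_1,\dots)\in W(C): c_i\in I_{p^it}\text{ for all }i\}.$$

\begin{lemma}\label{lem:witt}
The $\cI_t$ are ideals, and $\cI_s\cI_t\subseteq\cI_{s+t}$. The quotient $W(C)/\cI_t$ is flat over $W(k)$, and its reduction modulo $p$ is $C/I_t$.
\end{lemma}

\begin{proof}
Give the $i$-th coordinate weight $p^i$. The $i$-th Witt addition polynomial is homogeneous of weight $p^i$, and the $i$-th multiplication polynomial is bihomogeneous of weight $(p^i,p^i)$. This gives the first assertion.

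We have $p(c_0,c_1,\dots)=(0,c_0^p,c_1^p,\dots)$. Moreover $c_i^p\in I_{p^{i+1}t}$ if and only if $c_i\in I_{p^it}$. So $W(C)/\cI_t$ is $p$-torsion free. The image of $\cI_t$ in $C$ is clearly $I_t$.
\end{proof}

\section{The Hilbert function inequality: completion of the proof}\label{sec:second}

The method produces an inequality between smoothed Hilbert functions. We first name this inequality and compare it with iterated sums.

\begin{setting}\label{set:order}
Fix $d\geq1$. For a real power series $F=\sum a_iz^i$ and $w>0$, put
$$\langle F\rangle_w(t)=\sum_{i\geq0}a_i\frac{(t-iw)_+^d}{d!}.$$
For each $t$ this is a finite sum. We write $F\succeq_dG$ if $\langle F\rangle_1(t)\geq\langle G\rangle_1(t)$ for all real $t$. Note that $\langle(1-z)F\rangle_1=\Delta\langle F\rangle_1$, and that $\langle F\rangle_1(t)$ involves only the $a_i$ with $i<t$.
\end{setting}

\begin{lemma}\label{lem:order}
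In Setting \ref{set:order}, the following hold.
\begin{enumerate}
\item[(a)] If $F/(1-z)^{d+1}$ has nonnegative coefficients, then $F\succeq_d0$.
\item[(b)] There is an integer $j=j(d)$ such that $F/(1-z)^j$ has nonnegative coefficients whenever $F\succeq_d0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\Delta^d(t_+^d/d!)$ is nondecreasing, being the volume of $\{\sum\nu_i\leq t\}$ in $[0,1]^d$. Hence $\Delta^{d+1}(t_+^d/d!)\geq0$. The function $\langle F\rangle_1$ is a combination of its translates, with the coefficients of $F/(1-z)^{d+1}$ as weights.

(b) For $J>d$, let $\varphi(x)=\prod_{l=1}^J(1+x/l)=\sum_ie_ix^i$. The coefficient of $z^m$ in $F/(1-z)^{J+1}$ is $\sum_{i\leq m}a_i\varphi(m-i)$. It suffices to find, for some $J$ depending only on $d$, a positive measure $\mu$ on $[-1,\infty)$ with
\begin{equation}\label{eq:moment}
\varphi(x)=\int(x-s)_+^d\,d\mu(s)\qquad(x\geq0).
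\end{equation}
Indeed, the integral vanishes for $x\leq-1$. So the coefficient above equals $d!\int\langle F\rangle_1(m-s)\,d\mu(s)$, which is nonnegative.

We have $\varphi^{(d+1)}\geq0$ on $[0,\infty)$. By Taylor's formula with integral remainder, \eqref{eq:moment} therefore holds once $\sum_{i\leq d}e_ix^i$ is a nonnegative combination of polynomials $(x+\tau)^d$ with $0<\tau\leq1$.

Put $\Lambda=\sum_{l\leq J}1/l$ and $v=\Lambda x$. As $J\to\infty$, we have $\Lambda\to\infty$ while $\sum 1/l^2$ stays bounded. Hence $e_i/\Lambda^i\to1/i!$. So, as a polynomial in $v$, the sum $\sum_{i\leq d}e_ix^i$ tends to
$$\sum_{i\leq d}\frac{v^i}{i!}=\frac1{d!}\int_0^\infty(v+\sigma)^de^{-\sigma}\,d\sigma .$$
This limit is an interior point of the convex cone generated by the $(v+\sigma)^d$ with $\sigma>0$. To see this, take a nonzero linear functional that is nonnegative on the cone. Its value on $(v+\sigma)^d$ is a nonzero polynomial in $\sigma$, nonnegative for $\sigma>0$. So the functional is strictly positive on the integral.

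The limit is therefore interior to a subcone generated by finitely many $(v+\sigma_l)^d=\Lambda^d(x+\sigma_l/\Lambda)^d$. For large $J$, our polynomial lies in this subcone and every $\sigma_l/\Lambda$ is at most $1$.
\end{proof}

We can now prove the statement from which both theorems follow.

\begin{theorem}\label{thm:key}
In Setting \ref{set:data}, every finitely generated $R$-module $N$ satisfies
$$(1-z)^{d-n}H_{N\otimes_RE}(z)\succeq_dH_N(z).$$
Here $N\otimes_RE$ is regarded as an $E$-module.
\end{theorem}

\begin{proof}
Fix $0<w<1$. Put $V=N\otimes_{W(k)}W(C)$, and filter it by the sums of images
$$F^tV=\sum_{a\geq0}\m^aN\otimes\cI_{t-aw}.$$
Thus $F^tV=V$ for $t\leq0$. Give every quotient $V'$ of $V$ the image filtration, and write $f_{V'}(t)=\lambda(V'/F^tV')$.

Multiplication by an element of $\m$, in particular by $u_i$ or by $p$, maps $F^tV$ into $F^{t+w}V$. We have $\widetilde b_i\in[\overline b_i]+pW(C)$, and $[\overline b_i]\in\cI_w$ by Proposition \ref{prop:param}. Therefore
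\begin{equation}\label{eq:raise}
u_iF^tV\subseteq F^{t+w}V\quad(i\leq n),\qquad \widetilde b_iF^tV\subseteq F^{t+w}V\quad(i\leq r).
\end{equation}

\emph{Step 1: the Hilbert function of $V$.} Since $W(C)$ is flat over $W(k)$, the modules $V_a=\m^aN\otimes W(C)$ filter $V$, with factors $(\m^aN/\m^{a+1}N)\otimes_kC$. We claim that
\begin{equation}\label{eq:strict}
F^tV\cap V_a=\sum_{a'\geq a}\m^{a'}N\otimes\cI_{t-a'w}.
\end{equation}
The summands of $F^tV$ with $a'<a$ all lie in $N\otimes\cI_{t-aw}$. Since $W(C)/\cI_{t-aw}$ is flat (Lemma \ref{lem:witt}), we have
$$(N\otimes\cI_{t-aw})\cap V_a=\m^aN\otimes\cI_{t-aw}.$$
This proves \eqref{eq:strict}. It follows that $V/F^tV$ is filtered with factors $(\m^aN/\m^{a+1}N)\otimes_kC/I_{t-aw}$. Lemma \ref{lem:volume} gives
\begin{equation}\label{eq:V}
f_V=\lambda_0\langle H_N\rangle_w .
\end{equation}

\emph{Step 2: cutting by the diagonal.} For a function $f$ vanishing on $(-\infty,0]$, put $(\Sigma_wf)(t)=\sum_{i\geq0}f(t-iw)$. This operator preserves inequalities. Let $g$ be one of the elements $u_i-\widetilde b_i$, and let $V'$ be a quotient of $V$. By \eqref{eq:raise} there is an exact sequence
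$$V'/F^{t-w}V'\xrightarrow{\ g\ }V'/F^tV'\to V'/(gV'+F^tV')\to0 .$$
So $f_{V'/gV'}(t)\geq f_{V'}(t)-f_{V'}(t-w)$. Summing gives $\Sigma_wf_{V'/gV'}\geq f_{V'}$.

Apply this successively for $i=1,\dots,n$. By Lemma \ref{lem:diagonal}, the final quotient is $X=N\otimes_RY$, where $Y=B/KB$. Together with \eqref{eq:V}, we obtain
\begin{equation}\label{eq:lower}
\Sigma_w^nf_X\geq\lambda_0\langle H_N\rangle_w .
\end{equation}

\emph{Step 3: counting generators.} The ring $Y$ is an $E$-algebra through $E\to D/KD\to Y$, and $\n Y=\fa Y$. Put $N_E=N\otimes_RE$, so that $X=N_E\otimes_EY$. Each $F^tX$ is a $Y$-submodule, and \eqref{eq:raise} gives $\n F^tX\subseteq F^{t+w}X$. Since $N$ generates $N_E$ over $E$, it follows that
\begin{equation}\label{eq:order}
\cI_{t-aw}\cdot(g\otimes1)\subseteq F^tX\qquad\text{for all }g\in\n^aN_E .
\end{equation}

Choose a composition series $N_E=M_0\supset M_1\supset\cdots$ refining the $\n$-adic filtration. Write $M_l=Eg_l+M_{l+1}$ with $g_l\in\n^{a_l}N_E$, in such a way that $\sum_lz^{a_l}=H_{N_E}(z)$. The images of the $M_l\otimes_EY$ filter $X/F^tX$. The $l$-th factor is generated over $Y$ by $g_l\otimes1$. It is killed by $\n Y$ and, by \eqref{eq:order}, by $\cI_{t-a_lw}$.

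Now $Y/\n Y=B/\fa B=C/\fb$ and $(y)\subseteq\fb$. So the $l$-th factor is a quotient of $C/(I_{t-a_lw}+(y))$. Lemma \ref{lem:volume} gives
\begin{equation}\label{eq:upper}
f_X\leq\lambda_0\,\Delta^d\langle H_{N_E}\rangle_w .
\end{equation}

Combine \eqref{eq:lower} and \eqref{eq:upper}, and cancel $\lambda_0$. The result is
$$\Sigma_w^n\Delta^d\langle H_{N_E}\rangle_w\geq\langle H_N\rangle_w .$$
For fixed $t$ and $\frac12\leq w\leq1$, both sides are sums of boundedly many terms, each continuous in $w$. Let $w\to1$. The left side becomes $\langle(1-z)^{d-n}H_{N_E}\rangle_1$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $n=\dim S$ and $d=n-h$. If $d=0$, the result holds with $j=0$, since $\operatorname{gr}_\m N$ is generated by $N/\m N$ over a polynomial ring in $n$ variables. So assume $d\geq1$. By Lemma \ref{lem:order}(b), it suffices to show that
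\begin{equation}\label{eq:goal}
(1-z)^{-h}H_{N/PN}\succeq_dH_N .
\end{equation}

Choose a flat local map $S\to S'$, where $S'$ is complete with maximal ideal $\m S'$ and algebraically closed residue field. This base change preserves regularity and Hilbert series. Any minimal prime $P'$ of $PS'$ has height $h$. Replacing $PS'$ by $P'$ can only decrease $H^{(1)}_{N/PN}$. By Lemma \ref{lem:order}(a), we may therefore assume that $S$ is complete with algebraically closed residue field $k$.

Suppose $k$ has characteristic $p$. Fix $t$ and an integer $M>\max\{t,0\}$. Apply Theorem \ref{thm:key} with $K=\m^M$, $D=S/P$ and $E=D/KD$ to the module $N/\m^MN$. This truncation leaves the Hilbert functions unchanged in degrees below $M$. So we obtain \eqref{eq:goal} at $t$.

Suppose $k$ has characteristic zero, so that $S=k[[u_1,\dots,u_n]]$. Here we use the classical diagonal. The module $(S/P)\widehat\otimes_kN$ has Hilbert series $H_{S/P}H_N$. Its quotient by the $n$ diagonal elements is $N/PN$. The exact sequence of Step 2, with ordinary lengths, gives the coefficientwise inequalities
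$$\frac{H_{N/PN}}{(1-z)^{n+1}}\geq\frac{H_{S/P}H_N}{1-z}\geq\frac{H_N}{(1-z)^{d+1}} .$$
The second holds because $\operatorname{gr}_\m(S/P)$ contains a polynomial ring on $d$ linear forms. Lemma \ref{lem:order}(a) now gives \eqref{eq:goal}.
\end{proof}

The theorem extends to arbitrary algebras over $S$, in a form that refines Krull's height theorem.

\begin{corollary}
Let $S\to R$ be a local map from a regular local ring to a Noetherian local ring. Let $P\subset S$ be a prime of height $h$, and let $N$ be a finitely generated $R$-module. Then $H^{(h+j)}_{N/PN}\geq H^{(j)}_N$ for some $j$, where Hilbert functions are computed over $R$.
\end{corollary}

\begin{proof}
By \cite{AFH94}, the map $S\to\widehat R$ factors as a flat local map $S\to S'$ with regular closed fiber, followed by a surjection. Then $S'$ is regular, and a minimal prime $P'$ of $PS'$ has height $h$. Apply Theorem \ref{thm:main} to $P'$ and $\widehat N$, and note that $\widehat N/P'\widehat N$ is a quotient of $\widehat N/P\widehat N$.
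\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lech}]
Let $\m$ and $\n$ be the maximal ideals of $R$ and $E$, and let $n$ be the embedding dimension of $R$. The case $n=0$ is trivial. Otherwise, by Lemma \ref{lem:order}(b), it suffices to prove $H_E\succeq_nH_R$.

Fix $t$ and an integer $M>\max\{t,1\}$. Choose $M'\geq M$ such that $\n^{M'}$ maps into $\m^MR'$. Replace $R$, $E$ and $R'$ by
$$R/\m^M,\qquad E/(\m^ME+\n^{M'}),\qquad R'/\m^MR'.$$
This preserves the hypotheses, the integer $n$, and the Hilbert functions in degrees below $M$. So we may assume all three rings are Artinian.

By Cohen's theorem, $R=S/K$ with $S$ a complete regular local ring of dimension $n$. Base change along $S\to S'$ as in the proof of Theorem \ref{thm:main}, and replace $R'$ by one of its local factors. Since $R$ and $E$ have the same residue field, $E$ remains local and its Hilbert series is unchanged. We may thus assume that all three rings have the same algebraically closed residue field $k$.

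Suppose $k$ has characteristic $p$. Write $R'=R[[x_1,\dots,x_c]]/J$. The image of $J$ in $k[[x]]$ is generated by $c$ elements. By flatness, $J\cap\m R[[x]]=\m J$, so $J$ is generated by $c$ elements as well. Lift these to $f_1,\dots,f_c\in S[[x]]$, and put $D_0=S[[x]]/(f_1,\dots,f_c)$.

The ring $D_0$ is finite over $S$ and has dimension at least $n$, hence exactly $n$. Also $D_0/KD_0=R'$. Let $D$ be a quotient domain of $D_0$ of dimension $n$. Applying Theorem \ref{thm:key} to $E\to R'\to D/KD$, with $N=R$ and $d=n$, gives $H_E\succeq_nH_R$.

Suppose $k$ has characteristic zero. Then $R\to E\to R'$ are maps of finite-dimensional $k$-algebras with nilpotent augmentation ideals. Spread them out over a finitely generated $\mathbb Z$-subalgebra of $k$, together with an $R$-basis of $R'$ and a presentation $R'/\m R'=k[x_1,\dots,x_c]/\overline J$, where $\overline J$ contains a power of $(x)$. By generic freeness, after inverting one element the following are the same in all fibers: the Hilbert functions of $R$ and $E$, the freeness of $R'$ over $R$, and the equality $\dim\overline J/(x)\overline J=c$. A geometric fiber over a closed point satisfies the hypotheses in positive characteristic, and the previous case applies.
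\end{proof}

\end{document}
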